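\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ms}{\mathsf}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[The critical gKdV equation below the soliton mass]{The focusing mass-critical generalized KdV equation below the soliton mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study the focusing quintic Korteweg--de Vries equation with large data in the critical space $L^2(\R)$. It has been conjectured that every solution whose mass is smaller than that of the soliton is global and scatters. We prove this conjecture. The main new ingredient is a Morawetz estimate for the deviation of a solution from the family of solitons, valid for deviations of any size and for all masses below the threshold.
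\end{abstract}

\maketitle

\section{Introduction}

In this article we determine the long time behavior of real-valued solutions to the focusing mass-critical generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
u_t+\Big(u_{xx}+\frac34u^5\Big)_x=0,\qquad u(0)=u_0\in L^2(\R),
\end{equation}
with mass below that of the soliton. The factor $\frac34$ can be removed by multiplying $u$ by a constant; it is there to make the threshold mass equal to $\pi$. The mass and energy
\[
M(u)=\int u^2\ud x,\qquad E(u)=\int\frac12u_x^2-\frac18u^6\ud x
\]
are conserved. The equation and the mass are invariant under translations, the reflection $u(-t,-x)$, and the scaling $\lambda^{1/2}u(\lambda^3t,\lambda x)$. The soliton is the solution $Q(x-t)$, where
\[
Q(x)=\Big(\frac{2}{\cosh 2x}\Big)^{1/2},\qquad M(Q)=\pi,\qquad E(Q)=0 .
\]

Kenig, Ponce and Vega \cite{KPV} showed that \eqref{gkdv} is locally well-posed in $L^2$ and that small solutions scatter. The soliton does not scatter, and solutions of slightly larger mass can blow up \cite{Merle,MMR}. This leads to the following conjecture; see \cite[Conjecture 1.4]{KKSV} and \cite[Conjecture 1.2]{DG}.

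\begin{conj}[Scattering below the soliton mass]\label{conj}
If $M(u_0)<M(Q)$, then the solution to \eqref{gkdv} is global and scatters, and $\|u\|_{L^5_xL^{10}_t(\R\times\R)}$ is bounded by a constant that depends only on $M(u_0)$.
\end{conj}

\begin{rem}
A solution is a function that lies in $C_tL^2_x\cap L^5_xL^{10}_t$ on compact time intervals and satisfies the Duhamel formula. It \emph{scatters} if there are $u_\pm\in L^2$ with $\|u(t)-e^{-t\partial_x^3}u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$. By \cite{KPV}, the spacetime bound implies both global existence and scattering.
\end{rem}

Below the soliton mass, global existence is classical in $H^1$ \cite{Wein,KPV} and has been extended to some Sobolev spaces of smaller positive order \cite{FLP,Farah,MSWX}. These results give no information on the asymptotics. Killip, Kwon, Shao and Visan \cite{KKSV} reduced Conjecture~\ref{conj} to the nonexistence of almost periodic solutions, assuming a statement about the quintic Schr\"odinger equation that was later proved by Dodson \cite{DNLS}. For the \emph{defocusing} equation, Dodson \cite{DKdV} excluded such solutions using Tao's monotonicity formula \cite{Tao}, which says that the center of energy moves to the left faster than the center of mass; see also \cite{KS,CLS}. For the focusing equation, Dodson and Gavrus \cite{DG}, building on the Liouville theorem of Martel and Merle \cite{MM}, excluded the solutions that stay close to the soliton for all time. As they explain, the missing piece is a substitute for Tao's formula. We provide one.

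\begin{thm}\label{main}
Conjecture~\ref{conj} holds for all $u_0\in L^2(\R)$ with $M(u_0)<M(Q)$.
\end{thm}

Our approach is similar in spirit to the work of Lawrie, Oh and Shahshahani \cite{LOS} on wave maps from the hyperbolic plane. They carry out the rigidity step of the Kenig--Merle method \cite{KM} with a Morawetz estimate for the deviation of the solution from a nontrivial stationary state. The nonlinearity is not expanded around that state. Instead, the sign of the Morawetz density is checked pointwise for deviations of every size, so that the estimate applies to large data. Here the stationary state is the soliton, and the deviation from it is measured by
\[
w=u_x-\frac12\cot(m)\,u^3,
\]
where $m$ is a primitive of $u^2$. The multiplier is an explicit function of the primitives of $u^2$ and $w^2$. Its construction, and the proof of the resulting pointwise inequality, are the main new part of the paper.

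\begin{rem}
The proof shows that there is no nonzero almost periodic solution with mass less than $M(Q)$, which is \cite[Conjecture 1.3]{DG}. In particular there is no breather, standing or traveling, below the soliton mass.
\end{rem}

\subsection{Outline of the paper}
In Section~\ref{s:mass} we introduce $w$ and show that $w^2$ is a conserved density. Theorem~\ref{main} is proved in Section~\ref{s:scat}. Starting from the almost periodic solution of \cite{KKSV}, we construct a global $H^1$ solution whose mass and energy are localized on average. We then prove the Morawetz estimate and use it to show that no such solution exists.

\section{The mass coordinate and coercivity of the energy}\label{s:mass}

Let $u\in H^1$ have mass $M\le M_0<\pi$. Put
\begin{equation}\label{defs}
m(x)=\frac{\pi-M}2+\int_{-\infty}^xu^2,\qquad C=\cot m,\qquad S=1+C^2,\qquad w=u_x-\frac12Cu^3 .
\end{equation}
Then $m$ stays in a compact subinterval of $(0,\pi)$. Implicit constants may depend on $M_0$. In the limiting case $M=\pi$, the function $w$ vanishes for every translate and rescaling of $\pm Q$.

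The first lemma is a form of the sharp Gagliardo--Nirenberg inequality \cite{Wein}, which in the variable $m$ is Wirtinger's inequality for $u^2$.

\begin{lem}\label{l:coerc}
We have $2E(u)=\int w^2\ud x$ and $\|u\|_{L^\infty}^2+\|u_x\|_{L^2}\lesssim E(u)^{1/2}$. Moreover,
\begin{equation}\label{Su4}
(Su^4)_x=4Su^3w .
\end{equation}
\end{lem}

\begin{proof}
Both \eqref{Su4} and $w^2=u_x^2-\frac14u^6-\frac14(Cu^4)_x$ follow from $C_x=-Su^2$. Integrating \eqref{Su4} gives $\|u\|_{L^\infty}^4\lesssim\|u\|_{L^\infty}^2\|w\|_{L^2}$. The bound for $u_x$ then follows from \eqref{defs}.
\end{proof}

By Lemma~\ref{l:coerc} and \cite{KPV}, a solution of mass less than $\pi$ that lies in $H^1$ at one time is global. On compact time intervals it is a limit in $C_tH^1_x$ of $H^\infty$ solutions.

\begin{lem}\label{l:cons}
If $u$ is an $H^\infty$ solution of mass less than $\pi$, then
\begin{align}
(u^2)_t&=\Big(3u_x^2-(u^2)_{xx}-\frac54u^6\Big)_x,\label{consu}\\
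(w^2)_t&=\Big(3w_x^2-(w^2)_{xx}+\frac34u^4w^2-6Cuw^3\Big)_x .\label{consw}
\end{align}
\end{lem}

\begin{proof}
Multiplying \eqref{gkdv} by $2u$ gives \eqref{consu}. Hence $m_t+m_{xxx}=3u_x^2-\frac54u^6$, and by the chain rule
\begin{align*}
w_t+w_{xxx}={}&\big(\tfrac92Su^4-\tfrac{15}4u^4-9Cuu_x\big)u_{xx}-3Cu_x^3+\big(\tfrac{39}2S-15\big)u^3u_x^2\\
&+\big(\tfrac{45}8-15S\big)Cu^6u_x+\big(\tfrac38+3C^2\big)Su^9 .
\end{align*}
We substitute $u_{xx}=w_x+\frac32Cu^2u_x-\frac12Su^5$ and $u_x=w+\frac12Cu^3$ to get
\[
w_t+w_{xxx}=\big(\tfrac34u^4-9Cuw\big)w_x-3Cw^3+\tfrac32(3+C^2)u^3w^2+\tfrac34Cu^6w .
\]
The right side multiplied by $2w$ equals $(\frac34u^4w^2-6Cuw^3)_x$.
\end{proof}

\section{Scattering below the soliton mass}\label{s:scat}

\subsection{Reduction to almost periodic solutions}
We collect the results that we use from the literature. The first is continuous dependence \cite[Theorem 3.1]{KKSV}. If $u$ is a solution on a compact interval containing $0$ and $u_n(0)\to u(0)$ in $L^2$, then $u_n$ exists on that interval for large $n$, and $u_n\to u$ in $C_tL^2_x\cap L^5_xL^{10}_t$. Also $|\partial_x|^{1/6}u_n\to|\partial_x|^{1/6}u$ in $L^6_{t,x}$, and so $u_n\to u$ in $L^6_{t,x}$ by Bernstein's inequality.

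The second is the family of linear estimates of \cite{KPV,KPV2}, in the form given in \cite[Proposition 2.2]{DKdV}. If $v_t+v_{xxx}=F$, then
\begin{equation}\label{lin}
\||\partial_x|^{\alpha_1}v\|_{L^{p_1}_xL^{q_1}_t}\lesssim\|v(t_0)\|_{L^2}+\||\partial_x|^{-\alpha_2}F\|_{L^{p_2'}_xL^{q_2'}_t},
\end{equation}
where each $(p_i,q_i,\alpha_i)$ is one of $(\infty,2,1)$, $(6,6,\frac16)$, $(4,\infty,-\frac14)$.

The third is the following.

\begin{thm}[\cite{KKSV,DNLS}]\label{t:ap}
If Theorem~\ref{main} fails, then there is a maximal-lifespan solution of mass $M\in(0,\pi)$ whose orbit is precompact in $L^2$ modulo translations and scalings.
\end{thm}

This is \cite[Theorem 1.11]{KKSV}. Its hypothesis is a uniform spacetime bound for a focusing quintic Schr\"odinger equation up to mass $2M$. The ground state of that equation has mass $2\sqrt{6/5}\,M(Q)>2M$, so the hypothesis holds by \cite{DNLS}.

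For $0\ne f\in L^2$ define $N(f)>0$ and $x(f)\in\R$ by
\[
\int e^{-\xi^2/N(f)^2}|\hat f|^2\ud\xi=\frac12\|f\|_{L^2}^2,\qquad \int\tanh\big(N(f)(x-x(f))\big)f^2\ud x=0 .
\]
These parameters are continuous in $f$ and equivariant under the symmetries, and $N(f)^2M(f)\le2\|f_x\|_{L^2}^2$. For a solution we write $N(t)=N(u(t))$ and $x(t)=x(u(t))$.

Let $\cX$ be the $L^2$ closure of the set of all translates, rescalings and reflections of the orbit in Theorem~\ref{t:ap}. It is invariant under the flow, and
\[
\cK=\{f\in\cX:N(f)=1,\ x(f)=0\}
\]
is compact. In this subsection and the next, constants may depend on $\cX$. By compactness and continuous dependence there is $\delta>0$ such that every solution with data in $\cK$ exists for $|t|\le\delta$ and satisfies $\frac12\le N(t)\le2$, $|x(t)|\le1$ and $\|u\|_{L^6_{t,x}}\lesssim1$ there. Rescaling, we find that for every solution in $\cX$,
\begin{equation}\label{locconst}
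\tfrac12N(t)\le N(t')\le2N(t)\qquad\text{if }|t-t'|\le\delta N(t)^{-3},
\end{equation}
and that $N(t)\to\infty$ at a finite endpoint of the lifespan. Summing over intervals as in \eqref{locconst}, we obtain on any compact interval $I$ in the lifespan
\begin{equation}\label{sum}
\sup_{t,t'\in I}|x(t)-x(t')|+\int_I\!\int u^6\ud x\ud t\lesssim\int_IN^2\ud t+\frac1{\min_IN}.
\end{equation}

Finally we record Kato's smoothing inequality \cite{Kato}. For $\psi=R\tanh(x/R)$ and $I=[t_1,t_2]$, identity \eqref{consu} and approximation by smooth solutions give
\begin{equation}\label{kato}
\int_I\!\int\psi'u_x^2\ud x\ud t\lesssim\sum_{i=1,2}\Big|\int\psi u^2(t_i)\ud x\Big|+\frac{|I|}{R^2}+\int_I\!\int u^6\ud x\ud t .
\end{equation}

\subsection{Extraction of a critical element with localized energy}

\begin{prop}\label{p:crit}
If Theorem~\ref{main} fails, then there are a solution $u_*\in C(\R;H^1)$ with $0<M(u_*)<\pi$ and a continuous function $x(t)$ such that $|x(t)|\lesssim1+t$ for $t\ge0$ and
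\begin{equation}\label{tight}
\lim_{L\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x-x(t)|>L}u_*^2+(\partial_xu_*)^2\ud x\ud t=0 .
\end{equation}
\end{prop}

The division into self-similar solutions, rapid cascades and quasi-solitons below, and the use of \eqref{kato} to gain a derivative, follow \cite{DKdV}. Since that paper treats the defocusing equation and does not state \eqref{tight}, we give complete proofs. We start with the self-similar case.

\begin{lem}\label{l:ss}
No solution in $\cX$ defined on $[0,\infty)$ satisfies $N(t)\sim t^{-1/3}$ for $t\ge1$.
\end{lem}

\begin{proof}
Suppose that $u$ is such a solution. For $k\ge1$ let $u^k$ be the function $2^{k/2}u(8^kt,2^kx)$, translated in space so that $x(u^k(1))=0$. All spacetime norms below are over $t\in[1,8]$, where $N(u^k(t))\sim1$. By continuous dependence, $\{u^k\}$ is precompact in $C_tL^2_x\cap L^5_xL^{10}_t$.

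Let $\Delta_{\le j}$ have symbol $\zeta(2^{-j}|\xi|)$, where $\zeta$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. Put $\Delta_j=\Delta_{\le j}-\Delta_{\le j-1}$ and
\[
a_j^k=\langle\Delta_ju^k(1),u^k(1)\rangle,\qquad S_j^k=2^j\|\Delta_ju^k\|_{L^\infty_xL^2_t}+2^{-j/4}\|\Delta_ju^k\|_{L^4_xL^\infty_t}.
\]
The functions $(u^k)^5$ form a precompact set in $L^1_xL^2_t$. Hence by \eqref{lin} the $S_j^k$ are bounded, and tend to $0$ as $j\to\infty$ uniformly in $k$. Therefore
\[
\e_j:=\sup_k\sum_{i\le j}2^{(i-j)/24}S_i^k\to0\qquad\text{as }j\to\infty .
\]
By interpolation, $\|\Delta_{\le i}u^k\|_{L^{24/5}_xL^{12}_t}\lesssim2^{i/24}\e_i$. Thus $(\Delta_{\le i}u^k)^5-(\Delta_{\le i-1}u^k)^5$ has norm $\lesssim2^{-5i/6}\e_i^4S_i^k$ in $L^{6/5}_{t,x}$. It is annihilated by $\Delta_j$ if $i\le j-5$. So \eqref{lin} gives
\begin{equation}\label{ss1}
S_j^k\lesssim(a_j^k)^{1/2}+\sum_{i\ge j-4}2^{5(j-i)/6}\e_i^4S_i^k .
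\end{equation}

Next, the increment of $\langle\Delta_{\le j}u^k,u^k\rangle$ over $[1,8]$ equals $\frac32\Omega(u^k)$, where $\Omega(v)=\iint v^5\partial_x\Delta_{\le j}v$. Note that $\Omega(\Delta_{\le j-1}u^k)=0$. For $i\ge j$, every nonzero term in the expansion of $\Omega(\Delta_{\le i}u^k)-\Omega(\Delta_{\le i-1}u^k)$ has one factor $\Delta_iu^k$ and a second factor $\Delta_lu^k$ with $i-4\le l\le i$. We place these two in $L^\infty_xL^2_t$ and the other four in $L^4_xL^\infty_t$. Since $u^{k+1}(1)$ is a translate of $\sqrt2\,u^k(8,2\,\cdot)$, the result is
\[
\Big|a_{j+1}^{k+1}+\sum_{i\le j}(a_i^{k+1}-a_i^k)\Big|\lesssim\sum_{i\ge j}2^{j-i}\e_i^4\sum_{l=i-4}^i(S_l^k)^2 .
\]
Average over $1\le k\le n$, and let $n\to\infty$ along a sequence for which the averages of $a_j^k$ and $(S_j^k)^2$ have limits $\bar a_j$ and $\bar b_j$ for all $j$. The sum on the left telescopes. With $B_j=\sup_{i\ge j}\bar b_i$ we get $\bar a_j\le o(1)B_{j-5}$ as $j\to\infty$. By \eqref{ss1} and Cauchy--Schwarz, $B_j\le o(1)B_{j-5}$. It follows that $\sum_{j\ge0}4^j\bar a_j<\infty$.

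Hence there are $k_n\to\infty$ such that $\sum_{j=0}^n4^ja_j^{k_n}$ is bounded. A subsequence of $u^{k_n}(1)$ then converges in $L^2$ to an element of $H^1$, whose evolution is global. By continuous dependence $u^{k_n}(0)$ converges along this subsequence. This contradicts $N(u^k(0))=2^kN(u(0))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:crit}]
We proceed in three steps.

\medskip\noindent\textbf{Step 1: Existence of long intervals.}
We claim that $(\min_IN)\int_IN^2\ud t$ is unbounded as $u$ ranges over the solutions in $\cX$ and $I$ over the compact intervals in their lifespans. Suppose that it is bounded.

First, no maximal-lifespan solution in $\cX$ has $\inf N>0$. Such a solution would have $\int N^2\ud t<\infty$. Its lifespan would then be bounded, $N(t)\to\infty$ at both ends, and $x(t)$ would be bounded by \eqref{sum}. Near either end, $\int\psi u^2\ud x=M\psi(x(t))+o(1)$. In \eqref{kato} we let $I$ exhaust the lifespan and then let $R\to\infty$, to obtain $u_x\in L^2_{t,x}$. So $u$ is global, which is a contradiction.

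Second, there is $K\ge1$ such that for every solution in $\cX$,
\begin{equation}\label{qc}
\min\{N(t_1),N(t_3)\}\le KN(t_2)\qquad\text{whenever }t_1<t_2<t_3 .
\end{equation}
Otherwise, take a sequence of counterexamples with $K\to\infty$ and with $t_2$ a minimum point of $N$ on $[t_1,t_3]$. Normalize them so that $t_2=0$ and $u(0)\in\cK$. A limit of these solutions has $N\ge1$ on its whole lifespan, which we have just excluded.

Now take any solution in $\cX$ defined at $t=0$. After a reflection, $\inf_{t\ge0}N(t)=0$. Choose $t_0>0$ with $N(t_0)<K^{-2}N(0)$. Applying \eqref{qc} twice with $t_1=0$, we get first $N(t)<K^{-1}N(0)$ for $t\ge t_0$, and then $N(t')\le KN(t)$ for $t'>t\ge t_0$. So the solution is forward global and $N(t)\to0$. Our assumption on $I=[t_0,t]$ gives $(t-t_0)N(t)^3\lesssim1$. For large $t$ we have $N(t_0)>2N(t)$, and so $(t-t_0)N(t)^3\ge\delta$ by \eqref{locconst}. This contradicts Lemma~\ref{l:ss}.

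\medskip\noindent\textbf{Step 2: A solution of finite energy.}
By Step 1 there are solutions $u_n$ in $\cX$ and intervals $I_n=[0,T_n]$ such that $x(u_n(0))=0$ and $R_n=\int_{I_n}N_n^2\ud t$ satisfies $R_n\min_{I_n}N_n\to\infty$. For large $n$ we have $T_n\le R_n^3$, and $|x(u_n(t))|\lesssim R_n$ on $I_n$ by \eqref{sum}. By \eqref{kato} there is a constant $K_1$ with
\[
\int_{I_n}g_n\ud t\le K_1R_n,\qquad g_n(t)=\int\operatorname{sech}^2(x/R_n)(\partial_xu_n)^2\ud x .
\]
Let $t_n$ maximize $\int_0^t(g_n-2K_1N_n^2)$ over $t\in I_n$. The maximum is nonnegative, so $\int_{t_n}^{T_n}N_n^2\ge R_n/2$. By maximality, $\int_{t_n}^tg_n\le2K_1\int_{t_n}^tN_n^2$ for $t\in[t_n,T_n]$.

Move $t_n$ to $0$, normalize the data to lie in $\cK$, and pass to a limit $u$. The rescaled $R_n$ tend to infinity. So the rescaled intervals eventually cover every compact part of the forward lifespan of $u$, and the weights in $g_n$ are eventually bounded below on every compact set by a fixed constant. Lower semicontinuity gives
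\[
\int_0^t\|u_x\|_{L^2}^2\lesssim\int_0^tN^2
\]
throughout the forward lifespan. Thus $u$ is a global $H^1$ solution, $N(t)$ is bounded, and $tE(u)\lesssim\int_0^tN^2$. Since $E(u)>0$, the set $\{t\ge0:N(t)\ge c\}$ has positive lower density for some $c>0$.

\medskip\noindent\textbf{Step 3: Localization of the energy.}
Let $\cY$ be the set of $f\in\cX\cap H^1$ with $x(f)=0$ and $E(f)\le E(u)$, with the $L^2$ topology. By Lemma~\ref{l:coerc} it is bounded in $H^1$, and hence closed in $L^2$. The sets $\{f\in\cY:N(f)\ge c'\}$, $c'>0$, are compact, so $\cY$ is locally compact. Evolution by \eqref{gkdv} followed by recentering defines a continuous flow on $\cY$.

By Step 2, the time averages along the orbit of $u$ converge vaguely, along a sequence of times, to a finite nonzero measure $\mu$ on $\cY$. The flow maps $C_c(\cY)$ to itself, so $\mu$ is invariant. The bounded Borel functions $f\mapsto\int_{|x|>L}f^2+f_x^2$ decrease to $0$ as $L\to\infty$. By Birkhoff's theorem their time averages exist $\mu$-almost everywhere for integer $L$, decrease in $L$, and have integrals that tend to $0$. Hence \eqref{tight} holds for the solution starting from $\mu$-almost every $f$. The bound on $x(t)$ follows by summing over intervals as in \eqref{locconst}. Indeed, the displacement over each of them is controlled by $\int N^2\ud t$ over the preceding one, and $N$ is bounded.
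\end{proof}

\subsection{Morawetz estimate}\label{s:mor}
By scaling, any nonzero $H^1$ solution of mass less than $\pi$ can be normalized so that $2E=M$, that is, $\int w^2=\int u^2$. For such a solution put
\[
e=\frac{\pi-M}2+\int_{-\infty}^xw^2,\qquad\theta=e-m .
\]
Then $e$ has the same range as $m$, and $\theta\to0$ as $x\to\pm\infty$.

\begin{prop}\label{p:mor}
Let $u\in C(\R;H^1)$ solve \eqref{gkdv} with $0<2E(u)=M(u)\le M_0<\pi$. Then for all $R\ge1$ and $t_1<t_2$,
\begin{equation}\label{mor}
\begin{split}
\int_{t_1}^{t_2}\!\!\int_{|x|\le R}u^2w^4\ud x\ud t\lesssim{}&\sum_{i=1,2}\int_{|x|\le2R}|\theta(t_i,x)|\ud x\\
&+\frac1R\int_{t_1}^{t_2}\Big(1+\int_{R\le|x|\le2R}|\theta|\ud x\Big)\ud t ,
\end{split}
\end{equation}
with a constant that depends only on $M_0$.
\end{prop}

The integral $\int\theta\ud x$ is a multiple of the distance between the centers of $u^2$ and $w^2$, and so is an analogue of Tao's functional. Our multiplier is a nonlinear modification of $\theta$. Define
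\[
h(m)=m(\pi-m),\qquad b=\frac{h'}h,\qquad D=\frac2h,\qquad\phi=\frac{\sin m}h,\qquad\ell=\frac{\phi'}\phi=C-b ,
\]
so that
\begin{equation}\label{odes}
b'=-b^2-D,\qquad D'=-bD,\qquad\ell'=D-1-2b\ell-\ell^2 .
\end{equation}
Then set
\begin{equation}\label{Gamma}
\si=\sqrt{1+b\theta},\qquad G=\frac\theta{1+\si},\qquad\Gamma(m,e)=2\phi G .
\end{equation}
Note that $\si=1+bG$. Since $h(m)\si^2=h(e)+\theta^2$, the function $\si$ is bounded above and below in terms of $M_0$, and
\begin{equation}\label{domain}
D\theta^2\le2\si^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:mor}]
By approximation and rescaling we may assume that $u$ is an $H^\infty$ solution. Write $p=u^2$, $r=w^2$, $z=uw$, and let $\simeq$ denote equality up to an $x$-derivative. We will use $z^2=pr$ and $p_x=2z+Cp^2$. Put
\[
A=\Gamma_e=\frac\phi\si,\qquad\nu=\frac{A_e}A=-\frac b{2\si^2},\qquad\alpha=C\Gamma-2\Gamma_m .
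\]
The property of \eqref{Gamma} that we need first is $A_{ee}=3\nu^2A$.

Lemma~\ref{l:cons} gives $m_t$ and $e_t$. We integrate by parts once in the terms with $p_{xx}$ and $r_{xx}$, and subtract $\partial_x[(C\Gamma_m-\frac14S\Gamma)p^2]$, which removes the terms in $p^3$. This yields
\begin{align*}
\Gamma_mm_t&\simeq3\Gamma_mr-\alpha_mpz+2A_mrz+\tfrac14SAp^2r,\\
Ae_t&\simeq3Aw_x^2+(A_mp+A_er)r_x+\tfrac34Ap^2r-6CArz .
\end{align*}
Let $Y=w_x+\nu rw+\frac12Cpw$, so that
\[
r_x=2wY-2\nu r^2-Cpr,\qquad z_x=uY+r(1-\nu z).
\]
We add the two identities and $\partial_x(A_er^2+CAz^2+\alpha z)$. The terms in $r^3$, $p^2r$ and $pz$ cancel, and we are left with
\begin{gather*}
\partial_t\Gamma\simeq3AY^2+uY(\alpha-\alpha_ez)+rU,\\
U=\Gamma_m+C\Gamma-(3CA+\nu\alpha)z+(A_{em}-2\nu A_m-C\nu A)z^2 .
\end{gather*}
Now divide by $3$, add the $x$-derivative of a function $\Phi(m,e,z)$, and complete the square. With $\Pi=\frac13(\alpha-\alpha_ez)+\Phi_z$ and $\widetilde Y=Y+u\Pi/(2A)$, we obtain
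\begin{equation}\label{ident}
\frac13\partial_t\Gamma\simeq A\Big(\widetilde Y^2+p\,\cH+\frac12r\,\cV\Big),
\end{equation}
where
\begin{equation}\label{HVdef}
A\cH=\Phi_m-\frac{\Pi^2}{4A},\qquad\frac12A\cV=\frac13U+\Phi_e+(1-\nu z)\Phi_z .
\end{equation}

To describe our choice of $\Phi$ we introduce
\[
s=\frac1\si,\qquad y=\si-1,\qquad Z=sz,\qquad J=2G-Z,\qquad\widetilde G=G-\frac\si6J .
\]
At fixed $(e,z)$ we have
\begin{equation}\label{rules}
2\si G_m=\si^2-2\si+DG^2,\qquad2\si\si_m=-b\si^2-DG(1+\si),\qquad Z_m=-s\si_mZ ,
\end{equation}
while $\partial_e+(1-\nu z)\partial_z$ equals $\frac s2\partial_G$ at fixed $(m,J)$. We take
\[
\Phi=\phi\Big(\frac23G+\frac23CG^2-\frac43\si J-2\ell GJ-\frac12b\si J^2-\frac16DG(J^2+sZ^2)+\Psi\Big),
\]
where $\Psi=\Psi(m,G,J)$ is specified below. Substituting into \eqref{HVdef} and using \eqref{odes} and \eqref{rules}, we find
\begin{align}
\cV&=\tfrac23b\ell J^2+\Psi_G,\label{V}\\
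\cH&=\cH_0+\si(\Psi_m+\ell\Psi)+\tfrac12(\si^2-2\si+DG^2)\Psi_G\notag\\
&\qquad+\Big(b\si J-sDG\big(G-\tfrac{1+\si}2J\big)+\ell\widetilde G\Big)\Psi_J-\tfrac14\Psi_J^2 .\label{H}
\end{align}
Here the derivatives of $\Psi$ are taken in the variables $(m,G,J)$, and
\[
\cH_0=\tfrac12DZ^2+\si\big(2GJ-\tfrac23G^2\big)+\tfrac16(D-2b\ell)\si^2J^2+D^2G^2\,\ms H_1+D\ell G\,\ms H_2-\ell^2\widetilde G^2 .
\]
With the notation $[f_0,f_1,f_2]=f_0G^2+f_1GJ+f_2J^2$, the last two forms are
\[
\ms H_1=\big[-s^2-\tfrac43s,\ s^2+\tfrac53s,\ -\tfrac14(1+s)^2\big],\qquad\ms H_2=\big[2s,\ -\tfrac43-s,\ -\tfrac16(1+\si)\big].
\]
Let $D_0=D(\pi/2)=8/\pi^2$ and define
\begin{equation}\label{Psi}
\Psi=\begin{cases}
D_0G\,\big[\frac5{18}s^3,\ -\frac12s^2,\ \frac12s\big],&\si\ge1,\\[4pt]
DG\,\big(\frac16sZ^2+\big[\frac49,-\frac23,\frac16\big]\big)+D_0G\,\big[-\frac56,\ \frac13+\frac\si2,\ \frac12-\frac\si3\big],&\si\le1 .
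\end{cases}
\end{equation}
If $\si=1$, then $G=0$ or $D=D_0$, and in either case the two expressions agree. So $\Phi$ is locally Lipschitz in $x$, and \eqref{ident} holds almost everywhere, with the first expression used on $\{\si\ge1\}$. The heart of the proof is the pointwise bound
\begin{equation}\label{goal}
\cH\ge0,\qquad\cV\gtrsim G^2+J^2 .
\end{equation}

Let us first deduce \eqref{mor} from \eqref{goal}. Since $z=\si(2G-J)$, we get
\[
\partial_t\Gamma\ge c\,(\widetilde Y^2+u^2w^4)+\partial_x\mathcal F,
\]
where $\mathcal F$ collects the terms discarded in $\simeq$. As $\|u\|_{L^\infty}\lesssim1$, we have $|Y|+|(Aw)_x|\lesssim|\widetilde Y|+|u|+|w|$ and
\[
|\Gamma|\lesssim|\theta|,\qquad|\mathcal F|\lesssim|\theta|+u^2+w^2+|w\widetilde Y|+w^4 .
\]
Let $\chi$ be a smooth cutoff with $\chi=1$ on $[-R,R]$, support in $[-2R,2R]$, and $|\chi'|\lesssim1/R$. Integrating $(\chi A^2w^2)_x$ gives $\|\chi w^2\|_{L^\infty}\lesssim1+\|\chi\widetilde Y\|_{L^2}$. Hence
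\[
\int|(\chi^2)'\mathcal F|\ud x\lesssim\frac1R\Big(1+\|\chi\widetilde Y\|_{L^2}+\int_{R\le|x|\le2R}|\theta|\ud x\Big).
\]
We integrate the inequality for $\partial_t\Gamma$ against $\chi^2$ and absorb the term with $\widetilde Y$ by Young's inequality. This gives \eqref{mor}.

It remains to prove \eqref{goal}. We regard $\cH$ and $\cV$ as quadratic forms in $(G,J)$ whose coefficients depend on $\si$ and the parameters
\[
\ga=DG^2,\qquad\tau=\frac{D_0}D=\frac{4h}{\pi^2}\in(0,1],\qquad\om=\frac1\tau-1 .
\]
We have $b^2=2\om D$, so $y^2=2\om\ga$. By \eqref{domain},
\begin{equation}\label{range}
\ga=\rho\ga_*\ \text{ with }\rho\in[0,1],\qquad\ga_*=\frac{2\si^2}{(1+\si)^2},\qquad\rho\,\om=\om_*:=\frac14(\si-s)^2 .
\end{equation}
By continuity we may assume that $\rho>0$. The partial fraction expansion of the cotangent gives
\[
\ell=\ka\tau b,\qquad\ka=\sum_{n\ge1}\frac1{\tau+4n(n+1)} .
\]
The function $\ka(\tau)$ is convex and decreasing, with $\ka(0)=\frac14$, $\ka'(0)=-\frac1{16}(\frac{\pi^2}3-3)$ and $\ka(1)=\ka_0:=\frac{\pi^2}8-1$. Therefore
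\begin{equation}\label{kappa}
\frac\tau{64}\le\frac14-\ka\le\frac{3\tau}{160},\qquad0\le\ka-\ka_0\le\frac{1-\tau}{60}.
\end{equation}
In these parameters, $b\ell=2\ka(1-\tau)D$ and
\begin{equation}\label{H0}
\begin{split}
\frac{\cH_0}{D_0}={}&\frac{1+\om}2Z^2+\frac{\pi^2}8\si\Big(2GJ-\frac23G^2\Big)+\frac{1+(1-4\ka)\om}6\si^2J^2\\
&+\Big(\ga+\frac{y^2}2\Big)\ms H_1+\ka y\ms H_2-2\ka^2(1-\tau)\widetilde G^2 .
\end{split}
\end{equation}
We treat the two ranges of $\si$ in \eqref{Psi} separately. In each we reduce the bound for $\cH$ to the nonnegativity of a few forms that depend on a single variable. These are handled in Lemma~\ref{l:poly} below.

\medskip\noindent\textbf{Case 1: $\si\ge1$.}

\smallskip\noindent\emph{Case 1.1: The bound for $\cV$.}
By \eqref{V}, $\cV\ge D_0s^2[\frac56s^2,-s,\frac12]$, which is positive definite.

\smallskip\noindent\emph{Case 1.2: The bound for $\cH$.}
By \eqref{H},
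\begin{align*}
\frac{\cH-\cH_0}{D_0}={}&\big[\tfrac56s-\tfrac54s^2,\ 2s-\tfrac32,\ \tfrac32\si-\tfrac74\big]+\ga\big[\tfrac43s^3+\tfrac5{12}s^4,\ -\tfrac94s^2-\tfrac34s^3,\ s+\tfrac34s^2\big]\\
&+\ka\tau y\big[-\tfrac29s^2,\ \tfrac7{12}s,\ \tfrac13\big]-\tfrac14\tau\ga s^2\big(J-\tfrac12sG\big)^2 .
\end{align*}
Since $[\frac5{18}s^2,\frac7{12}s,\frac13]\ge0$, the third term is at least $-\frac18ys^2G^2$. In the fourth we replace $\tau$ by $1$.

Next write $\ka=\ka_0+(1-\tau)\ka_1$, with $0\le\ka_1\le\frac1{60}$. By \eqref{kappa}, the terms of \eqref{H0} that contain $\ka$ satisfy
\begin{multline*}
\tfrac16(1-4\ka)\om\si^2J^2+\ka y\ms H_2-2\ka^2(1-\tau)\widetilde G^2\\
\ge\ka_0y\ms H_2+(1-\tau)\big(\tfrac1{96}\si^2J^2+\ka_1y\ms H_2-\tfrac18\widetilde G^2\big).
\end{multline*}
After adding $\frac14G^2$, the form in the last parentheses has coefficients $f_0\ge\frac18$, $|f_1|\le\frac\si{24}$ and $f_2\ge\frac{\si^2}{240}$, so it is nonnegative. We conclude that
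\begin{equation}\label{c1}
\frac\cH{D_0}\ge\frac12(\om-\om_*)Z^2-\frac14\Big(1-\tau-\frac32(1-s)^2\Big)G^2+\ms K_1+\ga\,\ms C_1 ,
\end{equation}
where $\ms K_1$ and $\ms C_1$ collect the remaining terms:
\begin{align*}
24s^2\ms K_1=\big[&12-(16+2\pi^2)s+(6\pi^2-13)s^2+(91-6\pi^2)s^3-36s^4,\\
&-12+(52+2\pi^2)s+(\pi^2-96)s^2+(20+3\pi^2)s^3,\\
&8-\tfrac12\pi^2+36s+(\tfrac12\pi^2-34)s^2\big],\\
48\,\ms C_1=\big[&-64s-48s^2+64s^3+17s^4,\ 80s-60s^2-24s^3,\ -12+24s+12s^2\big].
\end{align*}
The quantity $1-\tau=\frac\om{1+\om}=\frac{\om_*}{\rho+\om_*}$ is $1$-Lipschitz in $\om$ and convex in $\rho$. At $\rho=1$ it equals $(\frac{1-s^2}{1+s^2})^2\le\frac32(1-s)^2$. Hence
\[
1-\tau-\tfrac32(1-s)^2\le\min\{\om-\om_*,\,1-\rho\}.
\]
Also $G^2=\frac14(Z+J)^2\le Z^2+\frac13J^2$. So \eqref{c1} gives
\[
\frac\cH{D_0}\ge(1-\rho)\big(\ms K_1-\tfrac1{12}J^2\big)+\rho\,(\ms K_1+\ga_*\ms C_1).
\]
This is nonnegative provided that, for $s\in[0,1]$,
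\begin{equation}\label{P12}
P_1:=24s^2\big(\ms K_1-\tfrac1{12}J^2\big)\ge0,\qquad P_2:=24s^2\big((1+s)^2\ms K_1+2\ms C_1\big)\ge0 .
\end{equation}

\medskip\noindent\textbf{Case 2: $\si<1$.}
By \eqref{range}, $\tau\le4\si^2/(1+\si^2)^2\le\frac43\si$. Moreover $2\ga+y^2\le(1+\si^2)^2/(1+\si)^2\le1$, so $\tau=2\ga/(2\ga+y^2)\ge2\ga$.

\smallskip\noindent\emph{Case 2.1: The bound for $\cV$.}
By \eqref{kappa}, $\frac23b\ell\ge(\frac13-\frac38\tau)D$. So \eqref{V} gives
\begin{align*}
\frac{24\cV}D&\ge4(J+sZ)^2+8(1+s)Z^2+\tau\,[-60,\ 4+36\si,\ 11-16\si]\\
&=(4+8\si+8\si^2-15\tau\si^2)(sZ)^2+\big(8+\tau(18\si^2-28\si)\big)sZJ+\big(4-2\tau(1-\si)\big)J^2 .
\end{align*}
Let $q=\si(1-\si)\le\frac14$. The first coefficient is at least $4+7q+\si$, the second has absolute value at most $8$, and the third is at least $4-4q$. Since $(4+7q)(4-4q)\ge16$, the form is positive definite, uniformly for $\si$ bounded away from $0$.

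\smallskip\noindent\emph{Case 2.2: The bound for $\cH$.}
We insert \eqref{Psi} and \eqref{H0} into \eqref{H}, use $\tau\ga=\ga-\frac12\tau y^2$, and separate the value at $\ka=\frac14$. The result is
\begin{equation}\label{c2}
\frac{288\cH}{D_0}=\om\ms A+s^2(\ms B+\ga\ms C_2)+\tau\ms T+288\mathcal E ,
\end{equation}
where
\begin{align*}
\ms A={}&96\si^2(J-G)^2+(1-\si)(24Z^2+32\si G^2+24\si J^2),\\
\ms B={}&\big[-16+92\si^2+(528-24\pi^2)\si^3-184\si^4,\\
&\ \ 16-112\si^2+(72\pi^2-12)\si^3-528\si^4+216\si^5,\\
&\ \ {-4}+36\si^2-432\si^3+711\si^4-192\si^5\big],\\
\ms C_2={}&\big[-32+64\si-272\si^2+24\si^3-18\si^4,\ \ 32-192\si+24\si^2+16\si^3+48\si^4,\\
&\ \ {-8}+80\si+72\si^2+32\si^3-32\si^4\big],\\
\ms T={}&\big[16+52\si-35\si^2-6\si^3+9\si^4,\ \ {-48}+60\si-98\si^2+98\si^3-24\si^4,\\
&\ \ 36-144\si+189\si^2-96\si^3+16\si^4\big],\\
\mathcal E={}&(\tfrac14-\ka)(1-\si)\ms N+\tfrac16(1-4\ka)\om\si^2J^2+(\tfrac18-2\ka^2)(1-\tau)\widetilde G^2,\\
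\ms N={}&\tfrac s9\big[12+4\si^2,\ -6-14\si-5\si^2,\ -\tfrac12\si(1+\si)\big]\\
&+\tau\big[\tfrac13(1-\si),\ 1-\tfrac7{18}\si+\tfrac5{12}\si^2,\ \tfrac13\si-\tfrac29\si^2\big].
\end{align*}
We bound three of the terms in \eqref{c2} from below.

In $\ms N$, the part with the factor $\tau$ increases $f_0$ and $f_2$ and decreases $|f_1|$. On $[0,1]$ we have $(6+14\si+5\si^2)^2\le(3+\si^2)(20+144\si)$, and so $\ms N\ge-\frac5{36}s(1+8\si)J^2$. By \eqref{kappa}, $\frac14-\ka\le\frac\si{40}$. The other terms of $\mathcal E$ are nonnegative. Thus
\[
288\mathcal E\ge-(1-\si)(1+8\si)J^2 .
\]
Next, suppose that
\begin{equation}\label{P3}
P_3:=\ms T+(3G+2J)^2\ge0\qquad\text{for }\si\in[0,1].
\end{equation}
Since $2\ga\le\tau\le1$, this implies $\tau\ms T\ge2\ga P_3-(3G+2J)^2$.

Finally, $\om=(2-\rho)\om_*+(1-\rho)^2y^2/(2\ga)$ and $\ms A\ge96\si^2(J-G)^2$. With $\Lambda=(6\si-1)(G+2J)$, the arithmetic--geometric mean inequality gives
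\[
\om\ms A\ge(2-\rho)\om_*\ms A+24(1-\rho)\si(1-\si)(J-G)\Lambda-3\ga\Lambda^2 .
\]

The resulting lower bound for \eqref{c2} is affine in $\rho$. It reads
\[
\frac{288\si^2\cH}{D_0}\ge(1-\rho)P_4+\frac\rho{(1+\si)^2}P_5 ,
\]
where
\begin{equation}\label{P45}
\begin{split}
\ms K_2&=\tfrac14(1-\si^2)^2\ms A+\ms B-\si^2(3G+2J)^2-\si^2(1-\si)(1+8\si)J^2,\\
P_4&=\ms K_2+\tfrac14(1-\si^2)^2\ms A+24\si^3(1-\si)(J-G)\Lambda,\\
P_5&=(1+\si)^2\ms K_2+2\si^2\big(\ms C_2+2\si^2P_3-3\si^2\Lambda^2\big).
\end{split}
\end{equation}
In both cases \eqref{goal} now follows from the next lemma.
\end{proof}

\begin{lem}\label{l:poly}
The forms $P_1,P_2$ in \eqref{P12} are nonnegative for $s\in[0,1]$. The forms $P_3,P_4,P_5$ in \eqref{P3} and \eqref{P45} are nonnegative for $\si\in[0,1]$.
\end{lem}

\begin{proof}
These are polynomials of degrees $n=4,6,4,6,8$ with values in the space of quadratic forms. On an interval parametrized affinely by $\lambda\in[0,1]$, we expand each of them in the Bernstein basis,
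\[
P=\sum_{k=0}^n\binom nk\lambda^k(1-\lambda)^{n-k}P^{(k)} .
\]
It suffices that every $P^{(k)}$ be nonnegative. For $P_1$ we use the interval $[0,1]$. For the other four we use $[0,\frac12]$ and $[\frac12,1]$; the first $n+1$ entries of a column belong to $[0,\frac12]$, and the last $n+1$ to $[\frac12,1]$. The coefficients $f_0,f_1,f_2$ of the forms $P^{(k)}$ are as follows, with errors less than $0.01$.
{\small
\[
\begin{array}{rrr|rrr|rrr}
\multicolumn{3}{c|}{P_1}&\multicolumn{3}{c|}{P_2}&\multicolumn{3}{c}{P_3}\\\hline
12&-12&3.07&12&-12&3.07&25&-36&40\\
3.07&5.93&12.07&11.02&-8.02&6.58&31.5&-28.5&22\\
1.83&9.51&15.89&9.82&-3.29&10.65&36.54&-25.08&11.88\\
16.25&11.14&14.53&8.56&2.38&15.31&39.94&-22.69&6.63\\
18.26&23.22&8&7.48&8.98&20.48&42.06&-19.75&4.25\\
&&&7.09&16.42&26.05&44.19&-16.81&1.88\\
&&&7.93&24.71&31.80&45.04&-13.33&2.38\\
&&&8.78&33.00&37.55&45&-7.75&3.75\\
&&&10.85&42.13&43.48&45&0&5\\
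&&&14.71&52.10&49.41&&&\\
&&&20.97&62.98&55.04&&&\\
&&&30.11&75.03&60.04&&&\\
&&&42.04&88.87&64&&&
\end{array}
\]
\[
\begin{array}{rrr|rrr}
\multicolumn{3}{c|}{P_4}&\multicolumn{3}{c}{P_5}\\\hline
32&-32&8&8&-8&2\\
29.33&-28&8&8&-7.5&2.25\\
26.98&-26.07&8.72&7.67&-7.18&2.71\\
27.32&-22.28&7.11&8.21&-6.94&2.91\\
31.18&-15.03&4.27&10.86&-6.15&2.52\\
38.45&-2.88&2.96&17.07&-3.35&1.59\\
49.14&16.08&5.63&28.27&3.42&0.98\\
59.84&35.03&8.29&45.34&16.08&2.24\\
73.96&60.78&14.94&67.96&35.86&6.93\\
91.53&95.23&28.02&90.57&55.64&11.62\\
112.70&140.70&49.70&118.73&82.55&19.74\\
138.85&200.63&79.92&152.08&117.81&32.86\\
174.13&278.61&115&189.08&161.96&52.52\\
&&&226.24&214.18&79.56\\
&&&257.34&271.41&112.74\\
&&&272.64&327.33&146.5\\
&&&258.52&370.45&168
\end{array}
\]}%
The first entries for $P_4$ and $P_5$ are exactly $8Z^2$ and $2Z^2$. All other entries satisfy $f_0>0$ and $4f_0f_2>f_1^2$, with room for the rounding errors.
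\end{proof}

\begin{rem}
The function $\Psi$ enters only through a total derivative, so it does not change the functional $\int\Gamma\ud x$. Without it $\cV$ is degenerate and $\cH$ changes sign. Its coefficients were found by trial, and we do not claim that they are optimal. What matters is that the proof of $\cH\ge0$ uses no restriction on $(m,e)$ other than $0<m,e<\pi$. This is why the argument reaches the sharp threshold.
\end{rem}

\subsection{Rigidity and end of the proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the theorem is false. Let $u=u_*$ be the solution of Proposition~\ref{p:crit}, rescaled so that $2E=M$. Write
\[
\mathcal T_L(t)=\int_{|x-x(t)|>L}u^2+u_x^2\ud x .
\]
For large $T$ we apply Proposition~\ref{p:mor} with $R=K_2T$, where the constant $K_2\ge1$ is chosen so that $|x(t)|\le R/2$ on $[0,T]$. Implicit constants may now depend on $u$.

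We first bound the left side of \eqref{mor} from below. By \eqref{tight} there is $L_0$ such that $\int_0^T\mathcal T_{L_0}\ud t\le MT/12$ for large $T$. Then $\mathcal T_{L_0}(t)\le M/2$ on a subset of $[T/3,2T/3]$ of measure at least $T/6$. At such a time, the interval $[-R,R]$ contains a point where $u^2\ge M/(4L_0)$ and a point where $u^2\le M/R$. For large $T$, identity \eqref{Su4} and H\"older's inequality give
\[
L_0^{-2}\lesssim\int_{|x|\le R}|u|^3|w|\ud x\lesssim\Big(\int_{|x|\le R}u^2w^4\ud x\Big)^{1/4}.
\]
Hence there is $c>0$ such that for all large $T$,
\begin{equation}\label{lower}
\int_{T/3}^{2T/3}\!\!\int_{|x|\le R}u^2w^4\ud x\ud t\ge cT .
\end{equation}

Now let $\e>0$, and choose $L$ such that $\int_0^T\mathcal T_L\ud t\le\e T$ for large $T$. There are times $t_1\in[0,T/3]$ and $t_2\in[2T/3,T]$ with $\mathcal T_L(t_i)\le3\e$. The function $\theta$ is bounded and vanishes at $x=\pm\infty$, and $|\theta_x|\lesssim u^2+u_x^2$. Therefore $|\theta(t,x)|\lesssim\mathcal T_L(t)$ whenever $|x-x(t)|>L$. So for large $T$ the right side of \eqref{mor} is $\lesssim1+L+\e T$, with a constant independent of $\e$, $L$ and $T$. Comparing with \eqref{lower} and letting $T\to\infty$, we get $c\lesssim\e$. Since $\e$ is arbitrary, this is a contradiction.
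\end{proof}

\end{document}
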